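\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\makeatletter
\let\c@equation\c@theorem
\makeatother
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Spec}{\operatorname{Spec}}

\title{$R(s,t)$ when $s$ grows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Put $K=t/s$. We prove that $R(s,t)\geq (cK/(\log K\log\log K))^s$ whenever $K$ is large and $s\geq\log K$. We also prove that $R(s,t)\leq (CK\log^2(s\log t)/\log t)^s$ for all $3\leq s\leq t$. Hence $R(s,t)=(K/(\log t)^{1+o(1)})^s$ for $\log t\leq s\leq\exp((\log t)^{o(1)})$.
\end{abstract}

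\maketitle

\section{Introduction}

The Ramsey number $R(s,t)$ is the least $N$ for which no graph on $N$ vertices avoids both a clique of size $s$ and an independent set of size $t$. The few known exact values are collected in \cite{Ra}. Even for $R(3,10)$ two candidates remain, $40$ and $41$, after the computation of Angeltveit \cite{An}. Beyond the reach of computation one asks for the rate of growth, and we study it when $s$ grows with $t$. Logarithms are natural, and $K=t/s$ throughout.

\begin{theorem}\label{t:lower}
There is an absolute constant $C$ such that, for all $s\geq3$ and $K\geq C$,
\[
R(s,t)\geq K^{-C}\left(\frac{K}{C\log K\log\log K}\right)^s.
\]
\end{theorem}

When $s\geq\log K$, the factor $K^{-C}$ can be absorbed by changing the constant in the denominator.

\begin{theorem}\label{t:upper}
There is an absolute constant $C$ such that, for all $3\leq s\leq t$,
\[
R(s,t)\leq\left(\frac{CK\log^2(s\log t)}{\log t}\right)^s.
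\]
\end{theorem}

\begin{cor}\label{c:main}
If $t\to\infty$ and $\log t\leq s\leq\exp((\log t)^{o(1)})$, then
\[
R(s,t)=\left(\frac{t}{s\,(\log t)^{1+o(1)}}\right)^s.
\]
\end{cor}

For fixed $s$, Ajtai, Koml\'os and Szemer\'edi \cite{AKS} proved that $R(s,t)=O(t^{s-1}/(\log t)^{s-2})$, and Kim \cite{Ki} matched this for $s=3$. The power of $t$ was determined by Mattheus and Verstra\"ete \cite{MV} for $s=4$ and by Brada\v{c} \cite{Br} in general. The power of $\log t$ was determined by OpenAI \cite{O1,O2} for $s\geq5$, and from this for $s=4$ in \cite{Ch,LZ}. For fixed $s$ those results are stronger than ours.

Less was known for growing $s$. Erd\H{o}s and Szekeres \cite{ES} proved
\begin{equation}\label{e:ES}
R(s,t)\leq\binom{s+t-2}{s-1}\leq\min\{t^{s-1},(2eK)^s\}\qquad(s\leq t).
\end{equation}
The bound of \cite{AKS} improves on this only for $s=O(\log t)$. For larger $s$, the best published savings we know of have the form $e^{-cs}$; see \cite{CGMS,GNNW,Mo}. In the other direction, Ma, Shen and Xie \cite{MSX} gained an exponential factor over the random construction when $K>1$ is fixed. Brada\v{c} \cite[Theorem 1.2]{Br} then proved $R(s,t)\geq K^{(1-o(1))s}$ as $s,K\to\infty$. His counting method gives a base of order $K/\log^2K$.

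Thus Theorem \ref{t:lower} gains a factor $(\log K)^{(1-o(1))s}$ for all $s\geq\log K$, including when $t$ is a large constant multiple of $s$. Theorem \ref{t:upper} improves \eqref{e:ES} by a superexponential factor for $s\leq\exp(o(\sqrt{\log t}))$. We do not close the gap when $s$ is linear in $t$, and we do not decide $R(3,10)$.

\subsection{Sources of the methods}
The graph behind Theorem \ref{t:lower} is the first of the two constructions in \cite{Br}. From \cite{O1,O2} we take the plan of describing sparse pairs of sets by short messages, and of building containers by testing against samples from a fixed list. There the descriptions come from incidence geometry in bounded dimension. Ours come from the polynomial Freiman--Ruzsa theorem \cite{GGMT}, which is uniform in the dimension. Its use for sets with biased inner products has a precedent in \cite{BLR}. The fingerprints in Section \ref{s:finger} follow \cite{KW,AR}.

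Theorem \ref{t:upper} uses the mean-field free energy of the hard-core model. To our knowledge, maximising weights of this kind also underlie the independence bound for fixed clique size in \cite{O3}. The argument excluding dense pairs is the ``big blue step'' of \cite{CGMS}.

\section{Outline of proof}

We write $\alpha(G)$ for the independence number. The letters $c$ and $C$ denote positive absolute constants which may change from line to line. Numbered constants are fixed.

\subsection{The lower bound}
Let $q$ be a sufficiently large power of $2$, and let $d\geq1$ be arbitrary. Put
\[
V=\F_q^d,\qquad n=d\log q,\qquad \beta_0=d+\log q,\qquad \Omega=\{(a,b)\in V^2:a\cdot b\neq0\}.
\]
Choose $(a_1,b_1),\ldots,(a_N,b_N)$ independently and uniformly from $\Omega$. In the graph $G(q,d,N)$ on $\{1,\ldots,N\}$, two vertices $i<j$ are adjacent when $a_i\cdot b_j=0$.

On a clique, the matrix $(a_i\cdot b_j)$ is triangular with nonzero diagonal. Its rank is at most $d$, so there is no clique of size $d+1$. An independent set gives a \emph{free sequence}, meaning a sequence in $\Omega$ with $a_i\cdot b_j\neq0$ for all $i\leq j$.

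\begin{prop}\label{p:lower}
There is an absolute constant $C$ such that, if $N\leq q^de^{-C\beta_0}$, then $\alpha(G(q,d,N))<Cqn\log\log q$ with positive probability.
\end{prop}

\begin{proof}[Proof of Theorem \ref{t:lower}]
Take $d=s-1$, and let $q$ be the largest power of $2$ with $Cq\log q\log\log q\leq K$. Then $K\geq q\geq cK/(\log K\log\log K)$. Proposition \ref{p:lower} gives
\[
R(s,t)\geq q^{s-1}e^{-C(s+\log q)}\geq K^{-C-1}(qe^{-C})^s. \qedhere
\]
\end{proof}

\subsection{The upper bound}
Call two vertex sets $(T,Y)$, not necessarily disjoint, a \emph{dense pair} if every vertex of $T$ is adjacent to at least half of $Y$.

\begin{prop}\label{p:upper}
Let $X$ be sufficiently large, let $M=16\log X$, and let $p>0$ satisfy $X/(2p)\leq e^{X/4}$. Let $G$ have $N\geq2e^X$ vertices and maximum degree at most $pN$. If $G$ has no dense pair with $|T|,|Y|\geq Ne^{-8MX}$, then
\[
\alpha(G)\geq\frac{X}{24Mp}-1.
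\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{t:upper}]
Put $L=\log(s\log t)$. By \eqref{e:ES} we may assume that $t$ is large and $L\leq\sqrt{\log t}$. Put $Q=10^7tL^2/\log t$ and $N_j=Q^j/j!$. For $j\leq s$ we have
\[
N_j\geq\big(t/(j\log t)\big)^j\geq t^{0.99j}.
\]
We show by induction on $j\leq s$ that a $K_j$-free graph $G$ with $\alpha(G)<t$ has fewer than $N_j$ vertices. This suffices, since $N_s\leq(eQ/s)^s$.

If $j\leq(\log t)^{2/3}$, then $N_j\geq t^{j-1}$ and \eqref{e:ES} applies. So let $j>(\log t)^{2/3}$, and suppose that $G$ has $N\geq N_j$ vertices. Put $p=j/Q$. By induction, every degree is less than $N_{j-1}\leq pN$.

Take $X=j\log t/(6000L)$. Then $X\geq8\log t$ and $X/(2p)\leq t^2\leq e^{X/4}$. Also $M\leq16L$, so $8MX\leq(j\log t)/40$. Therefore $Ne^{-8MX}\geq t^{0.96j}$ and $N\geq2e^X$.

Suppose that $(T,Y)$ is a dense pair with $|T|,|Y|\geq t^{0.96j}$. By \eqref{e:ES}, $T$ contains a clique of size $m=\lfloor j/2\rfloor$. At least a third of $Y$ has at least $m/4\geq j/9$ neighbours in this clique. Among these vertices, at least $|Y|/(3\cdot2^m)>t^{8j/9}$ have the same neighbours in it. By \eqref{e:ES} again, they contain a clique large enough to complete a $K_j$, which is impossible.

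Proposition \ref{p:upper} now gives $\alpha(G)\geq X/(24Mp)-1\geq4t-1$, a contradiction.
\end{proof}

Corollary \ref{c:main} follows at once from the two theorems. It remains to carry out three tasks:
\begin{enumerate}
\item Describe large pairs of subsets of $V$ with few orthogonal pairs.
\item Use these descriptions to count free sequences.
\item Find a vertex whose neighbourhood can be removed cheaply when there are no large dense pairs.
\end{enumerate}

\section{Sparse pairs}

Write $x^\perp=\{y\in V:x\cdot y=0\}$. For nonempty $Y\subseteq V$, say that $x$ is \emph{$Y$-light} if $|x^\perp\cap Y|\leq|Y|/(100q)$. Say that $x$ is \emph{$Y$-biased} if $|x^\perp\cap Y|$ differs from $|Y|/q$ by at least $|Y|/(2q)$.

Nonempty sets $A,B\subseteq V$ form a \emph{sparse pair} if every element of $A$ is $B$-light and every element of $B$ is $A$-light. The \emph{deficiency} of the pair is $\log(q^d/(|A||B|))$.

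\subsection{Biased vectors}
Let $\chi(u)=(-1)^{\operatorname{Tr}u}$, where $\operatorname{Tr}\colon\F_q\to\F_2$ is the trace. Put
\[
\widehat Y(\xi)=\frac1{|Y|}\sum_{y\in Y}\chi(\xi\cdot y),\qquad
\Spec(Y)=\{\xi\in V:|\widehat Y(\xi)|\geq1/(2q)\}.
\]
For an $\F_2$-subspace $U\subseteq V$, let $U^\circ=\{\xi:\chi(\xi\cdot u)=1\text{ for all }u\in U\}$. It has $q^d/|U|$ elements.

\begin{lemma}\label{l:fourier}
If $x$ is $Y$-biased, then $\lambda x\in\Spec(Y)$ for some $\lambda\in\F_q^*$. At most $4q^{d+3}/|Y|$ vectors are $Y$-biased. If $Y$ lies in a coset of $U$, then $\Spec(Y)$ is a union of at most $4q^2|U|/|Y|$ cosets of $U^\circ$.
\end{lemma}

\begin{proof}
The first claim follows from $\sum_{\lambda\neq0}\widehat Y(\lambda x)=q|x^\perp\cap Y|/|Y|-1$. Parseval's identity gives $|\Spec(Y)|\leq4q^{d+2}/|Y|$, which implies the second. For the third, note that $|\widehat Y|$ is constant on cosets of $U^\circ$.
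\end{proof}

In particular, every sparse pair satisfies $|A||B|\leq4q^{d+3}$.

\subsection{Additive structure}
Let $A$ be a nonempty subset of a finite vector space over $\F_2$. Let $E(A)$ count the solutions of $a_1+a_2=a_3+a_4$ in $A$, and let $H\geq2$. We use two published results.
\begin{itemize}
\item The Balog--Szemer\'edi--Gowers theorem \cite[Section 2.5]{TV}: if $E(A)\geq|A|^3/H$, then some $A'\subseteq A$ has $|A'|\geq H^{-C}|A|$ and $|A'+A'|\leq H^C|A'|$.
\item The theorem of Gowers, Green, Manners and Tao \cite{GGMT}: if $|A+A|\leq H|A|$, then $A$ is covered by at most $2H^{12}$ cosets of a subspace of size at most $|A|$.
\end{itemize}

\begin{lemma}\label{l:cells}
Let $\beta\geq\beta_0$, and let $(A,B)$ be a sparse pair of deficiency at most $\beta$. Then there are an $\F_2$-subspace $W$ with $|W|\leq e^{C\beta}|B|$, and disjoint subsets of $B$, called cells, with the following properties. The cells cover at least half of $B$. Each has at least $e^{-C\beta}|B|$ elements and lies in a set $\lambda W+u$ with $\lambda\in\F_q^*$ and $u\in V$.
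\end{lemma}

\begin{proof}
Every element of $B$ is $A$-biased, so $|\Spec(A)|\geq|B|/q$. Hence
\[
E(A)=\frac{|A|^4}{q^d}\sum_\xi|\widehat A(\xi)|^4\geq\frac{|A|^4|B|}{16q^{d+5}}\geq e^{-7\beta}|A|^3.
\]
The two results above give a subspace $U$ with $|U|\leq|A|$, and a set $Y\subseteq A$ in one coset of $U$ with $|Y|\geq e^{-C\beta}|A|$. Put $W=U^\circ$. Then $|W|\leq q^d/|Y|\leq e^{(C+1)\beta}|B|$.

Every element of $Y$ is $B$-light. So all but at most $|B|/50$ elements $b\in B$ have $|b^\perp\cap Y|\leq|Y|/(2q)$, and are therefore $Y$-biased. By Lemma \ref{l:fourier}, these elements are covered by at most $H=4q^3|U|/|Y|\leq e^{C\beta}$ sets of the form $\lambda W+u$. Partition them accordingly, and discard the parts of size less than $|B|/(4H)$. This loses at most a further $|B|/4$ elements.
\end{proof}

\subsection{Shrinking a container}

\begin{lemma}\label{l:shrink}
There is an absolute constant $C_1$ with the following property. For every $\beta\geq\beta_0$ and $\cA\subseteq V$, there is a family $\cF(\cA,\beta)$ of at most $\exp(C_1q\beta^2)$ subsets of $\cA$ such that the following holds. Let $(A,B)$ be a sparse pair of deficiency at most $\beta$ with $|\cA|>e^{C_1\beta}|A|$. Let $A_0\subseteq A\cap\cA$ have at most $e^{3\beta}$ elements. Then some $\cA'\in\cF(\cA,\beta)$ contains $A_0$ and satisfies $|\cA'|\leq e^{-\beta}|\cA|$.
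\end{lemma}

\begin{proof}
Apply Lemma \ref{l:cells}. A \emph{trial} consists of choosing a cell with probability proportional to its size, and then choosing $q$ independent uniform elements of it. The trial \emph{hits} $x$ if one of these elements is orthogonal to $x$.

Each chosen element is uniform on a set containing at least half of $B$. So a given $a\in A$ is hit with probability at most $1/50$.

Call $x$ \emph{exceptional} if it is biased for the random cell with probability at least $1/2$. By Lemma \ref{l:fourier} there are at most $8q^{d+3}e^{C\beta}/|B|\leq e^{C'\beta}|A|$ exceptional vectors, where $C'$ is absolute. Any other vector is hit with probability at least $(1-e^{-1/2})/2>0.19$.

Make $h=\lceil500\beta\rceil$ independent trials, and let $\cA'$ consist of the elements of $\cA$ hit at most $h/10$ times. By Hoeffding's inequality, a given element of $A_0$ is omitted with probability at most $e^{-h/100}\leq e^{-5\beta}$. The same bound holds for the probability that a given non-exceptional vector is kept. By the union bound and Markov's inequality, with probability at least $3/4$ we have $A_0\subseteq\cA'$ and
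\[
|\cA'|\leq e^{C'\beta}|A|+8e^{-5\beta}|\cA|\leq e^{-\beta}|\cA|,
\]
provided that $C_1\geq C'+2$. Call this event success.

It remains to confine $\cA'$ to a small family. For each triple $(A,B,A_0)$, fix $h$ cells for which the conditional probability of success is at least $3/4$. Let $S_1,\ldots,S_h$ be the sets $\lambda W+u$ containing them. Each cell has density at least $e^{-C\beta}$ in its set. So the successful outcomes have density at least $\delta=\exp(-Cq\beta^2)$ in $S_1^q\times\cdots\times S_h^q$.

There are at most $8^{q^d}$ triples. Hence, for each choice of $(W,S_1,\ldots,S_h)$, a random list of $\lceil3q^d/\delta\rceil$ outcomes has a positive probability of containing a successful outcome for every triple that led to this choice. Fix such a list for each choice. The number of choices is at most
\[
2^{(d\log_2q)^2}\,q^{(d+1)h}\leq\exp(Cq\beta^2).
\]
The set $\cA'$ depends only on $\cA$ and the outcome. Let $\cF(\cA,\beta)$ consist of the sets obtained from all the listed outcomes.
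\end{proof}

\section{A census of free sequences}

We now prove Proposition \ref{p:lower}. Put $\beta_j=2^j\beta_0$, and let $J\geq0$ be least with $\beta_J\geq n$. Since $n/\beta_0\leq\log q$, we have $J+1\leq C\log\log q$. Put
\[
\ell=\lceil C_0qn\rceil,\qquad k=(J+1)\ell,
\]
where $C_0$ is a large absolute constant. The constants $C_1,C_2,C_3$ and the implicit constants in the counting estimates will not depend on $C_0$. For large $q$ we have $k\leq e^{3\beta_0}$.

We show that every free sequence $(a_i,b_i)_{i\leq k}$ has a subsequence in a family that is too small to occur in $G(q,d,N)$.

\subsection{Choosing a scale}\label{s:scale}
Let $i\in S\subseteq[k]$. A \emph{separator} for $(S,i)$ is a sparse pair $(A,B)$ such that
\begin{equation}\label{e:sep}
a_u\in A\quad(u\in S,\ u\leq i),\qquad b_u\in B\quad(u\in S,\ u\geq i).
\end{equation}
The listed vectors themselves form a separator, because the sequence is free. Let $\delta_S(i)$ be the least deficiency of a separator. Then $\delta_S(i)\leq n$, and $\delta_S(i)$ cannot increase when $S$ shrinks.

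Put $S_J=[k]$. For $j=J,\ldots,1$, put
\[
T_j=\{i\in S_j:\delta_{S_j}(i)>\beta_j/2\},\qquad S_{j-1}=S_j\setminus T_j,
\]
and finally put $T_0=S_0$. By induction, $\delta_{S_j}(i)\leq\beta_j$ for all $i\in S_j$. The sets $T_0,\ldots,T_J$ partition $[k]$, so one of them has at least $\ell$ elements. Fix such a $j$, and write $\beta=\beta_j$, $S=S_j$ and $T=T_j$.

\subsection{Coarse containers}

\begin{lemma}\label{l:coarse}
There is an absolute constant $C_2$ such that, for each $S$ and $\beta$, there is a collection of at most $\exp(C_2qn\beta)$ lists $(\cA_i,\cB_i)_{i\in S}$ with the following properties. Every list satisfies $|\cA_i||\cB_i|\leq q^de^{C_2\beta}$ for all $i$. For every free sequence with $\delta_S\leq\beta$ on $S$, there is a list in which each $(\cA_i,\cB_i)$ satisfies \eqref{e:sep}.
\end{lemma}

\begin{proof}
Choose separators $(A_i,B_i)$ of deficiency at most $\beta$. Start with $\cA=V$ and go through $i\in S$ in decreasing order. As long as $|\cA|>e^{C_1\beta}|A_i|$, replace $\cA$ by the set given by Lemma \ref{l:shrink} for $A_0=\{a_u:u\in S,\ u\leq i\}$. Then record $\cA_i=\cA$.

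The set $\cA$ stays nonempty, and each replacement divides its size by at least $e^\beta$. So there are at most $n/\beta$ replacements in total. The list $(\cA_i)$ is determined by the indices at which they occur and the members of $\cF(\cA,\beta)$ that are chosen. This gives at most
\[
\big(1+k\exp(C_1q\beta^2)\big)^{n/\beta}\leq\exp(Cqn\beta)
\]
possibilities. Construct $(\cB_i)$ in the same way, going through $S$ in increasing order. Finally,
\[
|\cA_i||\cB_i|\leq e^{2C_1\beta}|A_i||B_i|\leq4q^{d+3}e^{2C_1\beta}\leq q^de^{C_2\beta}. \qedhere
\]
\end{proof}

\subsection{Fingerprints}\label{s:finger}
Suppose that $j\geq1$, so that $\beta\leq2n$. For $i\in T$, start from $(A,B)=(\cA_i,\cB_i)$. As long as $|A||B|>q^de^{-\beta/2}$, apply the first of the following rules that is available.
\begin{enumerate}
\item If $a_u$ is not $B$-light for some $u\in S$ with $u\leq i$, take the least such $u$ and replace $B$ by $B\setminus a_u^\perp$.
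\item If $b_u$ is not $A$-light for some $u\in S$ with $u\geq i$, take the least such $u$ and replace $A$ by $A\setminus b_u^\perp$.
\item Simultaneously delete from $A$ all vectors that are not $B$-light, and from $B$ all vectors that are not $A$-light.
\end{enumerate}
Each rule preserves \eqref{e:sep}. Rule (3) always deletes something, since otherwise $(A,B)$ would be a separator of deficiency less than $\beta/2$. So the procedure ends with $|A||B|\leq q^de^{-\beta/2}$.

Rules (1) and (2) multiply $|A||B|$ by at most $1-1/(100q)$, so they are used at most $Cq\beta$ times. Call the set of indices $u$ that they use the \emph{fingerprint} of $i$. The run is unchanged if, in the rules, $S$ is replaced by any subset of $S$ containing the fingerprint.

Put $r=\lceil8n/\beta\rceil$ and $g=\lfloor(\ell-1)/r\rfloor\geq\ell/(2r)$. Choose $i_0<\cdots<i_r$ in $T$ so that each block $T\cap(i_{p-1},i_p]$ has $g$ elements. Run the procedure at each $i_p$, and call the result $(A^p,B^p)$. The union $F$ of the fingerprints has size at most $(r+1)Cq\beta\leq C_3qn$.

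Put $D^p=B^0\cap\cdots\cap B^p$. These sets decrease, and $D^p$ contains $b_u$ for all $u\in S$ with $u\geq i_p$. Call block $p$ \emph{good} if $|D^{p-1}|\leq e^{\beta/4}|D^p|$. At most $4n/\beta\leq r/2$ blocks are not good. For $i$ in a good block $p$ we have
\begin{equation}\label{e:fine}
(a_i,b_i)\in A^p\times D^{p-1},\qquad |A^p||D^{p-1}|\leq q^de^{-\beta/4}.
\end{equation}
Let $I$ be the set of indices in good blocks but not in $F$. If $C_0$ is large, then $|I|\geq\ell/4-C_3qn\geq\ell/8$.

\subsection{The count}
Let $N\leq q^de^{-(C_2+1)\beta_0}$. A given sequence of length $m$ in $\Omega$ occurs as a subsequence of the $N$ random pairs with probability at most $\rho^m$. Here, since $|\Omega|\geq q^{2d}/2$,
\[
\rho=N/|\Omega|\leq q^{-d}e^{-C_2\beta_0-\beta_0/2}.
\]
Give such a sequence the weight $\rho^m$.

If $j=0$, keep the subsequence indexed by $S=T$. Sum over $S$, over the list in Lemma \ref{l:coarse}, and over the values $(a_i,b_i)\in\cA_i\times\cB_i$. The possible subsequences have total weight at most
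\[
2^k\exp(C_2qn\beta_0-\ell\beta_0/2).
\]

If $j\geq1$, keep the subsequence indexed by $F\cup I$. There are at most $16^k$ choices for $S$, $F$, $I$ and $\{i_0,\ldots,i_r\}$. Next choose the list in Lemma \ref{l:coarse}, and then the values on $F$, each of which lies in its set $\cA_i\times\cB_i$. These data determine every $A^p$ and $D^p$. Finally choose the values on $I$ using \eqref{e:fine}. The total weight is at most
\[
16^k\exp\big(C_2qn\beta+C_2C_3qn\beta-\ell\beta/32\big).
\]

We have $k=(J+1)\ell$, $J+1\leq C\log\log q$ and $\beta\geq\log q$. So if $C_0$ and then $q$ are large enough, both bounds are at most $\exp(-\ell\beta_0/64)$. Summing over $j$ gives
\[
\Pr\big(\alpha(G(q,d,N))\geq k\big)\leq(J+1)\exp(-\ell\beta_0/64)=o(1).
\]
This proves Proposition \ref{p:lower}. \qed

\section{Removing a neighbourhood}

We now prove Proposition \ref{p:upper}. Put $\lambda=e^X/N\leq1/2$. For a real vector $y$ on the vertices of $G$, write $y(P)=\sum_{x\in P}y_x$ and $e(y)=\sum_{xx'\in E(G)}y_xy_{x'}$. For $y\geq0$, put
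\[
f(y)=\sum_xy_x\Big(1+\log\frac{\lambda}{y_x}\Big)-e(y),
\]
where terms with $y_x=0$ vanish. Let $\Phi(U)$ be the maximum of $f$ over nonnegative vectors supported on $U$. We write $\Gamma(x)$ for the neighbourhood of $x$ in $U$, and $\Gamma[x]=\Gamma(x)\cup\{x\}$.

\begin{lemma}\label{l:step}
Under the hypotheses of Proposition \ref{p:upper}, if $\Phi(U)\geq5X$, then some $v\in U$ satisfies $\Phi(U\setminus\Gamma[v])\geq\Phi(U)-6MX$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{p:upper}]
The constant vector with sum $m=X/(2p)$ shows that
\[
\Phi(V(G))\geq m(X-\log m-pm/2)\geq X^2/(4p).
\]
Starting from $U=V(G)$, apply Lemma \ref{l:step} for as long as possible. The chosen vertices are independent, and there are at least $(X^2/(4p)-5X)/(6MX)$ of them.
\end{proof}

The rest of this section proves Lemma \ref{l:step}.

\subsection{The maximising weights}
Let $y$ attain $\Phi(U)$. The partial derivatives of $f$ tend to $+\infty$ at zero, so $y$ is positive on $U$. Stationarity gives
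\[
y_x=\lambda e^{-d_x},\qquad\text{where } d_x=y(\Gamma(x)).
\]
In particular $y(U)\leq e^X$. For $z\geq0$ supported on $U$, direct expansion gives
\[
f(y)-f(z)=D(z)+e(z-y),\qquad D(z)=\sum_{x\in U}y_x\,\varphi(z_x/y_x),
\]
where $\varphi(r)=r\log r-r+1\geq0$.

If $0\leq z_x\leq\lambda$ for all $x$, then for every set $P$,
\begin{equation}\label{e:ent}
\sum_{x\in P}z_x\Big(1+\log\frac\lambda{z_x}\Big)\leq(1+2X)z(P)+1.
\end{equation}
Indeed, the terms with $z_x<\lambda e^{-2X}$ sum to at most $(1+2X)e^{-X}\leq1$, and in the other terms the logarithm is at most $2X$.

From \eqref{e:ent} and $\Phi(U)\geq5X$ we get $y(U)\geq2$. Let $U_0=\{x\in U:d_x\leq4X\}$. Then $y(U\setminus U_0)\leq e^{-3X}$, so $y(U_0)\geq1$ and
\[
|U_0|\geq1/\lambda=Ne^{-X}.
\]

\subsection{Penalising a neighbourhood}
For $v\in U_0$, let $z\geq0$ be a vector supported on $U$ which minimises
\[
\big(f(y)-f(z)\big)+D(z)+Mz(\Gamma[v]).
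\]
All three terms are nonnegative, and at $z=y$ their sum is $M(d_v+y_v)\leq5MX$. Hence
\begin{equation}\label{e:cost}
f(y)-f(z)\leq5MX,\qquad D(z)\leq5MX.
\end{equation}
The minimiser is again positive on $U$. Put $\bar y=(y+z)/2$ and
\[
\zeta_x=\lambda e^{-\bar y(\Gamma(x))}=y_x\exp\Big(\tfrac12(y-z)(\Gamma(x))\Big).
\]
Stationarity says that $z_x=\zeta_x$ outside $\Gamma[v]$, and that $z_x=e^{-M/2}\zeta_x=X^{-8}\zeta_x$ on $\Gamma[v]$. In particular $z_x\leq\zeta_x\leq\lambda e^{-d_x/2}$.

Suppose that $z(\Gamma[v])\leq1$. By \eqref{e:ent}, setting $z$ to zero on $\Gamma[v]$ lowers $f(z)$ by at most $2+2X$. Together with \eqref{e:cost}, this proves the lemma. So assume, for a contradiction, that $z(\Gamma[v])>1$ for every $v\in U_0$.

\subsection{A common neighbour}
Fix $v\in U_0$, and put
\[
S_v=\Big\{w\in U:z_w\leq\Big(1-\frac1{4X}\Big)y_w\Big\}.
\]
Since $\varphi(r)\geq(1-r)^2/2$ for $r\leq1$, \eqref{e:cost} gives $y(S_v)\leq160MX^3\leq X^4$. Give weight $y_w\zeta_x$ to each pair $(w,x)$ with $w\in S_v$ and $x\in\Gamma(w)\cap U_0$. Let $Z_v$ be the total weight. We show that nearly all of it has $x$ adjacent to $v$.

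We have $z_v\leq1/2$ and $z(U\setminus U_0)\leq e^{-X}$. Therefore $\zeta(\Gamma(v)\cap U_0)\geq X^8/3$. Let $P$ be the set of $x\in\Gamma(v)\cap U_0$ with $\log(\zeta_x/y_x)\geq1$. Then $\zeta(P)\geq X^8/3-3d_v\geq X^8/4$. For $x\in P$,
\[
2\leq(y-z)(\Gamma(x))\leq y(\Gamma(x)\cap S_v)+\frac{d_x}{4X}\leq y(\Gamma(x)\cap S_v)+1.
\]
It follows that $Z_v\geq X^8/4$.

For $r\geq e^2$ we have $\varphi(r)\geq r$, so $z(\Gamma(w))\leq e^2d_w+D(z)$ for every $w$. The pairs with $x\notin\Gamma(v)$ therefore have total weight at most
\[
\sum_{w\in S_v}y_w\big(z(\Gamma(w))+\lambda\big)\leq e^2\big((1+2X)y(S_v)+1\big)+(5MX+1)y(S_v)\leq X^6.
\]
Here the term $\lambda$ accounts for $x=v$, and we applied \eqref{e:ent} to $y$, using $d_w=\log(\lambda/y_w)$.

\subsection{Finding a dense pair}
For a positive vector $b$ on $U$, let $\pi_b$ be the law of a vector $\Pi=(\Pi_u)_{u\in U}$ of independent Poisson variables with means $b_u$. Put
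\[
Y(w,\Pi)=\{x\in\Gamma(w)\cap U_0:\Pi_u=0\text{ for all }u\in\Gamma(x)\}.
\]
This set does not depend on $v$.

Choose $v$ uniformly from $U_0$. Given $v$, choose a triple $(w,\Pi,x)$ with $w\in S_v$ and $x\in Y(w,\Pi)$, with probability
\[
\lambda y_w\pi_{\bar y}(\Pi)/Z_v.
\]
Summing over $\Pi$ gives $y_w\zeta_x/Z_v$. So this is a probability distribution, and $x\notin\Gamma(v)$ with probability at most $4/X^2$.

Given $(v,w,\Pi)$, the vertex $x$ is uniform on $Y=Y(w,\Pi)$. By Markov's inequality, $v$ is adjacent to less than half of $Y$ with probability at most $8/X^2$. Also $\lambda|Y|<1$ with probability at most $\max_vy(S_v)/Z_v\leq4/X^4$.

Let $\mu$ be the law of $(v,w,\Pi)$. Let $\cE$ be the event that $|Y|\geq Ne^{-X}$ and $v$ is adjacent to at least half of $Y$. We have shown that $\mu(\cE)\geq1/2$.

Let $\nu$ be the law under which $v$, $w$ and $\Pi$ are independent, with $v$ uniform on $U_0$, $w$ distributed as $y/y(U)$, and $\Pi$ distributed as $\pi_y$. Since $G$ has no large dense pair,
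\[
\nu(\cE)\leq Ne^{-8MX}/|U_0|\leq e^{X-8MX}.
\]
The data processing inequality for relative entropy now gives
\begin{equation}\label{e:KL}
\mathrm{KL}(\mu\,\|\,\nu)\geq\mu(\cE)\log\frac1{\nu(\cE)}-\log2\geq4MX-X.
\end{equation}

On the other hand, on the support of $\mu$,
\[
\frac{d\mu}{d\nu}=\frac{\lambda|Y|\,y(U)}{Z_v}\cdot\frac{\pi_{\bar y}(\Pi)}{\pi_y(\Pi)}\leq e^{2X}\,\frac{\pi_{\bar y}(\Pi)}{\pi_y(\Pi)}.
\]
Given $(v,w,x)$, the coordinates of $\Pi$ vanish on $\Gamma(x)$ and are Poisson with means $\bar y_u$ elsewhere. So the conditional expectation of $\log(\pi_{\bar y}(\Pi)/\pi_y(\Pi))$ is
\[
\sum_{u\notin\Gamma(x)}y_u\,\varphi(\bar y_u/y_u)+\sum_{u\in\Gamma(x)}(y_u-\bar y_u)\leq D(\bar y)+d_x\leq\tfrac12D(z)+4X,
\]
by convexity of $D$. Thus $\mathrm{KL}(\mu\,\|\,\nu)\leq\frac52MX+6X$. For large $X$ this contradicts \eqref{e:KL}, and Lemma \ref{l:step} follows. \qed

\section{The remaining gap}

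The factor $\log\log q$ in Proposition \ref{p:lower} cannot be removed by a better analysis of the same random graph.

\begin{prop}\label{p:sharp}
Let $d\geq\log q$, let $\beta_0\leq\beta\leq n/100$, and let $N=\lfloor q^de^{-\beta}\rfloor$. With probability $1-o(1)$ as $q\to\infty$, we have $\alpha(G(q,d,N))\geq cqn\log(n/\beta)$.
\end{prop}

\begin{proof}
Take $g=\lfloor qn/100\rfloor$ consecutive windows of $w=\lfloor N/g\rfloor$ vertices, numbered $j=0,\ldots,g-1$. We expose them in order. We maintain a set $B_j\subseteq V$ with $B_0=V$ and $|B_j|\geq q^de^{-3j/q}$.

By Lemma \ref{l:fourier}, at least $q^d/2$ vectors $a$ are not $B_j$-biased. For such an $a$, let $\theta$ be the probability that a given vertex receives a pair in $\{a\}\times B_j$. Then $e^{-2\beta-3j/q}\leq w\theta\leq1/2$. Put $m_j=\lfloor n/(12(\beta+j/q))\rfloor$, so that $1\leq m_j\leq e^\beta$. Window $j$ contains at least $m_j$ such vertices with probability at least
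\[
\binom{w}{m_j}\theta^{m_j}(1-\theta)^w\geq\tfrac12(w\theta/m_j)^{m_j}\geq\tfrac12e^{-n/4}.
\]
Multinomial counts are negatively associated \cite{JP}. So the probability that no such $a$ succeeds is at most $\exp(-e^{3n/4}/4)$.

Choose a successful $a$, keep $m_j$ of its vertices, and put $B_{j+1}=B_j\setminus a^\perp$. Then $|B_{j+1}|\geq(1-2/q)|B_j|$, as required. The kept vertices form an independent set of size
\[
\sum_{j<g}m_j\geq\frac n{24}\sum_{j<g}\frac1{\beta+j/q}\geq cqn\log(n/\beta). \qedhere
\]
\end{proof}

For $\beta$ equal to a large constant multiple of $\beta_0$, this matches Proposition \ref{p:lower} up to a constant factor. Table \ref{tab:base} shows what is now known about $R(s,t)^{1/s}$ in two typical ranges.

\begin{table}[h]
\centering
\caption{Bounds on $R(s,t)^{1/s}/K$, up to constant factors}
\label{tab:base}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{l|c|c}
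 & $s=(\log t)^A$, $A\geq1$ fixed & $K$ large and fixed \\ \hline
earlier lower bound & $1/\log^2K$ & $1/\log^2K$ \\ \hline
Theorem \ref{t:lower} & $1/(\log K\log\log K)$ & $1/(\log K\log\log K)$ \\ \hline
Theorem \ref{t:upper} & $(\log\log K)^2/\log K$ & no improvement \\ \hline
earlier upper bound & $1$ & $1$
\end{tabular}
\end{table}

It is natural to conjecture that $R(s,t)^{1/s}=K/(\log K)^{1+o(1)}$ whenever $K\to\infty$ and $s\geq\log K$. By Theorem \ref{t:lower}, only the upper bound is missing. The obstacle in our argument is the factor $M=16\log X$ in Proposition \ref{p:upper}, which we do not know how to replace by a constant.

\begin{thebibliography}{99}

\bibitem{AKS} M. Ajtai, J. Koml\'os and E. Szemer\'edi, \emph{A note on Ramsey numbers}, J. Combin. Theory Ser. A 29 (1980), 354--360.

\bibitem{AR} N. Alon and V. R\"odl, \emph{Sharp bounds for some multicolor Ramsey numbers}, Combinatorica 25 (2005), 125--141.

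\bibitem{An} V. Angeltveit, \emph{$R(3,10)\leq41$}, arXiv preprint, January 2024.

\bibitem{BLR} E. Ben-Sasson, S. Lovett and N. Ron-Zewi, \emph{An additive combinatorics approach relating rank to communication complexity}, J. ACM 61 (2014), Article 22.

\bibitem{Br} D. Brada\v{c}, \emph{Off-diagonal Ramsey numbers}, arXiv:2605.28793.

\bibitem{CGMS} M. Campos, S. Griffiths, R. Morris and J. Sahasrabudhe, \emph{An exponential improvement for diagonal Ramsey}, arXiv:2303.09521.

\bibitem{Ch} K. Chen, \emph{A note on the logarithmic exponent of Ramsey number $r(4,t)$}, arXiv:2610.15293.

\bibitem{ES} P. Erd\H{o}s and G. Szekeres, \emph{A combinatorial problem in geometry}, Compositio Math. 2 (1935), 463--470.

\bibitem{GGMT} W. T. Gowers, B. Green, F. Manners and T. Tao, \emph{On a conjecture of Marton}, Ann. of Math. 201 (2025), 515--549.

\bibitem{GNNW} P. Gupta, N. Ndiaye, S. Norin and L. Wei, \emph{Optimizing the CGMS upper bound on Ramsey numbers}, arXiv:2407.19026.

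\bibitem{JP} K. Joag-Dev and F. Proschan, \emph{Negative association of random variables with applications}, Ann. Statist. 11 (1983), 286--295.

\bibitem{Ki} J. H. Kim, \emph{The Ramsey number $R(3,t)$ has order of magnitude $t^2/\log t$}, Random Structures Algorithms 7 (1995), 173--207.

\bibitem{KW} D. J. Kleitman and K. J. Winston, \emph{On the number of graphs without 4-cycles}, Discrete Math. 41 (1982), 167--172.

\bibitem{LZ} Q. Lin and Q. Zhang, \emph{The logarithmic exponent of the Ramsey number $r(4,t)$}, arXiv:2610.17891.

\bibitem{MSX} J. Ma, W. Shen and S. Xie, \emph{An exponential improvement for Ramsey lower bounds}, Invent. Math. (2026).

\bibitem{MV} S. Mattheus and J. Verstra\"ete, \emph{The asymptotics of $r(4,t)$}, Ann. of Math. 199 (2024), 919--941.

\bibitem{Mo} R. Morris, \emph{Some recent results in Ramsey theory}, arXiv:2601.05221.

\bibitem{O1} OpenAI, \emph{The sharp logarithmic exponent of $r(5,t)$}, preprint, 2026, github.com/openai/math.

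\bibitem{O2} OpenAI, \emph{Sharp logarithmic exponents for fixed off-diagonal Ramsey numbers}, preprint, 2026, github.com/openai/math.

\bibitem{O3} OpenAI, \emph{A logarithmic independence bound for clique-free graphs}, preprint, 2026, github.com/openai/math.

\bibitem{Ra} S. Radziszowski, \emph{Small Ramsey numbers}, Electron. J. Combin., Dynamic Survey DS1.

\bibitem{TV} T. Tao and V. Vu, \emph{Additive Combinatorics}, Cambridge University Press, 2006.

\end{thebibliography}

\end{document}
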